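\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}

\newcommand{\hf}{\frac12}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\jn}[1]{\llbracket #1\rrbracket}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ii}{\mathrm i}

\newtheorem{THM}{Theorem}[section]
\newtheorem{ASSP}{Assumption}[section]
\newtheorem{PROP}{Proposition}[section]
\newtheorem{LEM}{Lemma}[section]
\newtheorem{COR}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{DEF}{Definition}[section]
\newtheorem{REM}{Remark}[section]
\newtheorem{EX}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Convergence of Runge--Kutta discontinuous Galerkin methods with the TVB limiter to the entropy solution}
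\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}\medskip

In this paper, we prove that the explicit Runge--Kutta discontinuous Galerkin (RKDG) method of Cockburn and Shu converges to the entropy solution of a one-dimensional scalar conservation law with $f''>0$, for all initial data of bounded variation. The TVB minmod limiter is applied after every stage, and nothing is added to the scheme. In particular, there is no artificial viscosity, entropy correction or mesh-dependent cap on the slopes. The result holds for every polynomial degree, for the usual monotone fluxes, and for every strong stability preserving Runge--Kutta method that satisfies the necessary condition for linear stability. The CFL number has to lie below a threshold that is independent of the mesh. For the piecewise linear scheme, we obtain the explicit threshold $1/10$ for every strictly convex flux and every monotone numerical flux. The proof shows that a failure of the entropy condition would produce an increasing discrete wave that exists for all negative times, and then rules out such waves by an energy estimate.

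\section{Introduction}

Let $\Omega$ be a bounded interval with periodic boundary conditions, and let $u_0\in BV(\Omega)$. We consider the conservation law
\begin{equation}\label{eq-pde}
\partial_tu+\partial_xf(u)=0,\qquad u(\cdot,0)=u_0,
\end{equation}
with a strictly convex flux $f$. The Runge--Kutta discontinuous Galerkin (RKDG) method \cite{CS89,CS01} for \eqref{eq-pde} has three components: a discontinuous Galerkin (DG) operator $L_h$ on piecewise polynomials of degree $k$, an explicit strong stability preserving (SSP) Runge--Kutta (RK) method, and a slope limiter $\Lambda$. One time step of size $\tau$ reads
\begin{equation}\label{eq-rkdg}
\begin{gathered}
w^{n,i}=\sum_{l=0}^{i-1}\left(\alpha_{il}u^{n,l}+\tau\beta_{il}L_hu^{n,l}\right),\qquad u^{n,i}=\Lambda w^{n,i},\qquad 1\le i\le s,\\
u^{n,0}=u^n,\qquad u^{n+1}=u^{n,s}.
\end{gathered}
\end{equation}
We ask whether $u^n$ converges to the entropy solution when the mesh is refined at a fixed CFL number.

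For smooth solutions, the convergence of RKDG schemes without limiters is well understood. Zhang and Shu treated the second and third order schemes for nonlinear conservation laws \cite{ZS04,ZS10}. For linear equations, Sun and Shu \cite{SS20} showed that stability and consistency, together with a suitable spatial projection, give error estimates for explicit RK methods of any order. These results do not reach the situation for which \eqref{eq-rkdg} was designed, in which the solution has shocks and the limiter is active.

In that situation, Cockburn and Shu proved in 1989 that the cell averages are total variation bounded (TVB), so that a subsequence converges to a weak solution \cite{CS89}. To our knowledge, the limit has been identified as the entropy solution only for altered versions of \eqref{eq-rkdg}. One can cap the variation inside each cell by a power of the mesh size \cite{C98}, or add shock-capturing viscosity to a space-time DG method \cite{JJS95,CG96}. The cell entropy inequality of Jiang and Shu \cite{JS94} applies to semidiscrete and implicit schemes. More recently, Wei and Shu \cite{WS26} proved convergence for a semidiscrete scheme with additional damping, assuming a uniform $L^\infty$ bound. Explicit schemes with an additional entropy limiter were constructed in \cite{LGJS26,Sun26}. The obstacle for \eqref{eq-rkdg} itself is that an explicit stage produces entropy. Near a discontinuity this production does not vanish with the mesh size, and the limiter disturbs the cancellations between stages on which the stability of the RK method rests.

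More is known for second order finite volume and finite difference schemes with a convex flux. See Osher and Tadmor \cite{OT88}, Lions and Souganidis \cite{LS95}, Yang \cite{Y96,Y98}, LeFloch and Liu \cite{LL99} and Jiang \cite{J09}. In those schemes the slopes are determined by the cell averages. In a DG scheme they are independent unknowns, and for $k\ge3$ there are modes that the limiter does not see at all.

We prove that \eqref{eq-rkdg} converges to the entropy solution for every $k\ge1$ if the CFL number is below a mesh-independent threshold (Theorem \ref{thm-main}). The only stability condition on the SSP method is the one that is already needed for linear advection. Thus the principle of \cite{SS20}, that a stable and consistent RKDG scheme converges, survives the formation of shocks. No a priori bound on the numerical solution is assumed. For $k=1$ we give an explicit threshold (Theorem \ref{thm-P1}). The limiter is the generalized slope limiter of \cite{C98,CS01}, which replaces the solution in a troubled cell by a limited linear function.

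We do not prove a cell entropy inequality. We show that a failure of the entropy condition leads, at the scale of the mesh, to a solution of \eqref{eq-rkdg} that is defined for all negative times and has increasing cell averages. Such a wave of strength $\delta$ needs an entropy production of order $\delta^3$ per unit time, and we show that the scheme supplies only a small fraction of this amount. The idea of isolating a traveling expansion shock between two paths of extrema is due to Yang \cite{Y96,Y98}; see also \cite{LL99}. We implement it by a compactness argument. The treatment of the RK method builds on the energy identities of \cite{SS19,XZSW19}. The main new estimates concern the interaction of the limiter with the RK stages (Lemma \ref{lem-limiter}) and the decay of the modes that the limiter does not see (Lemma \ref{lem-decay}).

Section \ref{sec-not} describes the scheme and lists the assumptions. In Section \ref{sec-main} we state the main results and reduce them to the nonexistence of expansion waves, which is proved in Section \ref{sec-liou}. Section \ref{sec-app} verifies the assumptions for the usual schemes and derives the explicit threshold. Conclusions are drawn in Section \ref{sec-con}.

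\section{Notations and assumptions}\label{sec-not}

Let $I_j=[x_{j-\hf},x_{j+\hf}]$ be the cells, with lengths $h_j$ and $h=\max_jh_j$. The time step is uniform, $t^n=n\tau$, and all meshes satisfy
\begin{equation}\label{eq-cfl}
\lambda_0\le\mu_j:=\tau/h_j\le\lambda\le1
\end{equation}
with fixed $\lambda$ and $\lambda_0>0$. Let $V_h$ be the space of piecewise polynomials of degree at most $k$, where $k\ge1$. We write $\ip{\cdot,\cdot}$ and $\nm{\cdot}$ for the $L^2$ inner product and norm, with a subscript $j$ when they are taken on $I_j$. The jump at an interface is $[w]=w^+-w^-$, and $\Pi_1$ is the cellwise $L^2$ projection onto linear functions.

With the reference coordinate $\xi\in[-1,1]$ on $I_j$, we write $w\in V_h$ as
\[
w|_{I_j}=\bar w_j+p_j(\xi),\qquad z_{j+\hf}=\bar w_{j+1}-\bar w_j .
\]
Here $p_j$ belongs to the space $\cP$ of polynomials of degree at most $k$ with zero mean. We set
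\[
(p,q)=\hf\int_{-1}^1pq\,d\xi,\qquad |p|^2=(p,p),\qquad e(p)^2=p(1)^2+p(-1)^2.
\]
Quantities computed from $w=u^{n,l}$ carry the superscript $n,l$, or only $l$ when $n$ is fixed.

The DG operator is defined, with exact integration, by
\begin{equation}\label{eq-Lh}
\ip{L_hw,v}_j=\int_{I_j}f(w)\partial_xv\,dx-\hat f_{j+\hf}v^-_{j+\hf}+\hat f_{j-\hf}v^+_{j-\hf},\qquad\forall v\in V_h,
\end{equation}
where $\hat f_{j+\hf}=\hat f(w^-_{j+\hf},w^+_{j+\hf})$. The initial value $u^0$ is obtained by applying $\Lambda$ to the $L^2$ projection of $u_0$. We fix a compact interval $\cI$ that contains $[\inf u_0,\sup u_0]$ in its interior.

\begin{ASSP}[Fluxes]\label{as-flux}
$f:\mathbb R\to\mathbb R$ is strictly convex and $\hat f(v,v)=f(v)$. On $\cI\times\cI$, $\hat f$ is nondecreasing in its first argument and nonincreasing in its second, with Lipschitz constants $L_1$ and $L_2$, respectively. We set $L=L_1+L_2$.
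\end{ASSP}

\begin{ASSP}[Regularity of the fluxes]\label{as-reg}
$f\in C^2(\mathbb R)$ and $f''>0$. Moreover, if we write
$\hat f(a,b)=\hf(f(a)+f(b))-\hf Q(a,b)(b-a)$, then there is a function $\nu$ such that
\[
|Q(a,b)-\nu(v)|\le C(|a-v|+|b-v|),\qquad\forall a,b,v\in\cI,\quad a\ne b.
\]
\end{ASSP}

By monotonicity, $Q(a,b)\ge|f(b)-f(a)|/|b-a|$. Hence $|f'|\le\nu\le C$ on $\cI$.

\begin{ASSP}[Limiter]\label{as-lim}
There is a constant $M\ge0$ such that $u=\Lambda w$ has the following properties on every cell.
\begin{enumerate}
\item[(L1)] Either $u=w$, or $u=\bar w_j+\theta\,\Pi_1(w-\bar w_j)$ for some $\theta\in[0,1]$.
\item[(L2)] Both $u^-_{j+\hf}-\bar u_j$ and $\bar u_j-u^+_{j-\hf}$ lie within distance $Mh^2$ of the interval with endpoints $0$ and $\operatorname{minmod}(z_{j-\hf},z_{j+\hf})$.
\end{enumerate}
\end{ASSP}

Let $R_0=1$ and $R_i(y)=\sum_{l<i}(\alpha_{il}+\beta_{il}y)R_l(y)$. Then $R=R_s$ is the stability polynomial.

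\begin{ASSP}[SSP property]\label{as-ssp}
We have $\alpha_{il}\ge0$, $\sum_l\alpha_{il}=1$ and $0\le\beta_{il}\le\vartheta\alpha_{il}$ for some $\vartheta>0$. For each $l<s$, some $\beta_{il}$ is positive. The method is consistent, that is, $R'(0)=1$.
\end{ASSP}

\begin{ASSP}[Linear stability]\label{as-lin}
$|R(\ii y)|^2\le1+Cy^{2k+2}$ for real $y$ with $|y|\le1$.
\end{ASSP}

\begin{REM}
For linear advection on a uniform mesh, the upwind DG operator damps a wave with small scaled wave number $y$ at a rate of exact order $y^{2k+2}$ \cite{A04}. If Assumption \ref{as-lin} fails, the scheme without limiter therefore violates the von Neumann condition at every fixed CFL number.
\end{REM}

Define $\gamma_s=1$, and $\gamma_l=\sum_{i>l}\gamma_i\alpha_{il}$ and $b_l=\sum_{i>l}\gamma_i\beta_{il}$ for $l<s$. These numbers are positive, with $\gamma_0=1$ and $\sum_lb_l=1$. Multiplying by $\gamma_i$ and summing, we obtain the implication
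\begin{equation}\label{eq-sum}
E_i\le\sum_{l<i}\alpha_{il}E_l+\varepsilon_i\quad(1\le i\le s)\qquad\Longrightarrow\qquad E_s\le E_0+\sum_{i=1}^s\gamma_i\varepsilon_i .
\end{equation}
Each $w^{n,i}$ is a convex combination, with weights $\alpha_{il}>0$, of forward Euler steps of size $\tau\beta_{il}/\alpha_{il}$ from $u^{n,l}$. We denote the mesh ratio of such a step by $\mu_j'$, so that $0\le\mu_j'\le\vartheta\mu_j$.

We will also need the interface quantities
\begin{gather*}
A_j=f(w^+_{j-\hf})-\hat f_{j-\hf},\qquad B_j=f(w^-_{j+\hf})-\hat f_{j+\hf},\qquad K_j=|A_j|+|B_j|,\\
D_{j+\hf}=\int_{w^-_{j+1/2}}^{w^+_{j+1/2}}\big(f(v)-\hat f_{j+\hf}\big)\,dv,\qquad D=\sum_jD_{j+\hf}.
\end{gather*}
After an integration by parts in \eqref{eq-Lh}, we have on $I_j$
\begin{equation}\label{eq-strong}
\tau L_hw=\mu_j\big(m_j+X(\bar w_j,p_j)+r_j\big),\qquad m_j=f(w^+_{j-\hf})-f(w^-_{j+\hf})-A_j+B_j .
\end{equation}
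Here $X,r_j\in\cP$ are defined by
\[
(X(\bar w,p),q)=-\int_{-1}^1\partial_\xi f(\bar w+p)\,q\,d\xi,\qquad(r_j,q)=B_jq(1)-A_jq(-1),\qquad\forall q\in\cP.
\]
The following bound is standard.

\begin{PROP}[Interface dissipation]\label{prop-D}
If the traces of $w$ lie in $\cI$, then $D_{j+\hf}\ge0$, $A_{j+1}^2\le2L_1D_{j+\hf}$ and $B_j^2\le2L_2D_{j+\hf}$.
\end{PROP}
\begin{proof}
Let $a=w^-<b=w^+$; the other case is symmetric. For $v\in[a,b]$ we have $f(v)-\hat f(a,b)\ge\hat f(v,b)-\hat f(a,b)$. The right side increases from $0$ to $A_{j+1}$ with slope at most $L_1$, which gives the first two claims. For the third, use $f(v)\ge\hat f(a,v)$.
\end{proof}

Throughout, $C$ and $c_0$ denote positive constants that depend only on $k$, the RK method, $f$, $\hat f$ and $\cI$. The phrase ``$\lambda$ is small'' refers to a threshold with the same dependence. Constants $C_T$ may also depend on the final time $T$ and on $M$, $u_0$, $\Omega$ and $\lambda_0$.

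\section{Convergence to the entropy solution}\label{sec-main}

\subsection{Main results}

\begin{THM}[Convergence for every degree]\label{thm-main}
Let $k\ge1$. Under Assumptions \ref{as-flux}--\ref{as-lin}, there is $\lambda_\star>0$, depending only on $k$, the RK method, $f$, $\hat f$ and $\cI$, with the following property. If \eqref{eq-cfl} holds with $\lambda\le\lambda_\star$, then for every $T>0$ the solution of \eqref{eq-rkdg} satisfies
\begin{equation}\label{eq-conv}
\lim_{h\to0}\ \max_{t^n\le T}\nm{u^n-u(\cdot,t^n)}_{L^1(\Omega)}=0,
\end{equation}
where $u$ is the entropy solution of \eqref{eq-pde}.
\end{THM}

Note that $\lambda_\star$ does not depend on $M$, $T$, $\lambda_0$ or the total variation of $u_0$. For piecewise linear elements, Assumption \ref{as-reg} can be dropped and the threshold is explicit.

\begin{THM}[The second order scheme]\label{thm-P1}
Let $k=1$, and consider
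\[
u^{n,1}=\Lambda(u^n+\tau L_hu^n),\qquad u^{n+1}=\Lambda\left(\tfrac12u^n+\tfrac12(u^{n,1}+\tau L_hu^{n,1})\right).
\]
Under Assumptions \ref{as-flux} and \ref{as-lim}, the conclusion \eqref{eq-conv} holds whenever \eqref{eq-cfl} holds with $\lambda(L_1+L_2)\le\frac1{10}$.
\end{THM}

From now on we assume $2\vartheta\lambda L<1$. This is true in Theorem \ref{thm-P1}, where $\vartheta=1$.

\subsection{Estimates of the cell averages}

We recall the incremental form of Harten \cite{H83}, as used in \cite{CS89}. Suppose that $u^{n,l}$ has its traces in $\cI$, and set $\hat f^\circ_j=\hat f(u^-_{j+\hf},u^+_{j-\hf})$. By (L2), up to an error $O(Mh^2)$, the difference $u^+_{j+\hf}-u^+_{j-\hf}$ lies between $0$ and $2z_{j+\hf}$, and $u^-_{j+\hf}-u^-_{j-\hf}$ lies between $0$ and $2z_{j-\hf}$. Hence, for each Euler step,
\begin{equation}\label{eq-harten}
\mu_j'(\hat f_j^\circ-\hat f_{j\pm\hf})=\chi_j^\pm z_{j\pm\hf}+O(Mh^2),\qquad0\le\chi_j^+\le2\vartheta\lambda L_2,\quad0\le\chi_j^-\le2\vartheta\lambda L_1.
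\end{equation}
Up to $O(Mh^2)$, the Euler step maps $\bar u_j$ to
\begin{equation}\label{eq-mean}
\bar u_j+\chi_j^+z_{j+\hf}-\chi_j^-z_{j-\hf},
\end{equation}
which is a convex combination of $\bar u_{j-1}$, $\bar u_j$ and $\bar u_{j+1}$. Taking differences gives
\begin{equation}\label{eq-P}
\begin{gathered}
z^{n,i}=\sum_{l<i}\alpha_{il}P^{n,il}z^{n,l}+O(Mh^2),\\
(Pz)_{j+\hf}=\chi_j^-z_{j-\hf}+(1-\chi_j^+-\chi_{j+1}^-)z_{j+\hf}+\chi_{j+1}^+z_{j+\frac32}.
\end{gathered}
\end{equation}
The matrices $P$ are nonnegative, their columns sum to one, and their diagonal entries are at least $1-2\vartheta\lambda L>0$. The cancellation in step $n$ is
\[
\cC^n=\sum_{i=1}^s\gamma_i\sum_j\Big(\sum_{l<i}\alpha_{il}\big(P^{n,il}|z^{n,l}|\big)_{j+\hf}-\Big|\sum_{l<i}\alpha_{il}\big(P^{n,il}z^{n,l}\big)_{j+\hf}\Big|\Big).
\]
Each term of the sum over $i$ and $j$ is nonnegative.

\begin{LEM}\label{lem-tv}
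For small $h$ and $t^n\le T$, the averages and traces of all $u^{n,l}$ lie in $\cI$, and
\[
\sum_j\Big(|z^{n,l}_{j+\hf}|+e(p_j^{n,l})+K_j^{n,l}\Big)\le C_T,\qquad\sum_{t^n\le T}\cC^n\le C_T .
\]
\end{LEM}
\begin{proof}
There are at most $C_T/h$ cells and at most $C_T/h$ steps. By \eqref{eq-mean}, the range of the averages grows by $O(Mh^2)$ per stage. With (L2), the first claim follows by induction. By \eqref{eq-P} and \eqref{eq-sum},
$\nm{z^{n+1}}_{\ell^1}\le\nm{z^n}_{\ell^1}-\cC^n+C_Th$ and $\nm{z^{n,l}}_{\ell^1}\le\nm{z^n}_{\ell^1}+C_Th$. This bounds $z$ and $\cC$. The bounds for $e$ and $K$ follow from (L2).
\end{proof}

\subsection{Estimates inside a cell}\label{sec-cell}

In this subsection we work under the assumptions of Theorem \ref{thm-main}. For $k\ge3$, the polynomial $p_j$ can be large while $e(p_j)=0$, so (L2) does not control it.

\begin{LEM}[Uniform bound]\label{lem-linf}
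There is a constant $G\le C$ such that, if $\lambda$ is small, then $|p_j^{n,l}|\le G$ for small $h$ and $t^n\le T$.
\end{LEM}
\begin{proof}
Let $V(p)=|p|^2-(\xi,p)$. An Euler step maps $p$ to $p+\mu'\tilde X$, where
\[
(\tilde X,q)=\int_{-1}^1f(\bar w+p)\,q'\,d\xi-\hat f_{j+\hf}\,q(1)+\hat f_{j-\hf}\,q(-1),\qquad\forall q\in\cP .
\]
For $q=p$ the integrand is an exact derivative. Since the traces lie in $\cI$, we get $|(\tilde X,p)|\le C$. By strict convexity, $f(\bar w+y)-f(\bar w)-f'(\bar w)y\ge c_0(|y|-1)$ for $\bar w\in\cI$, and therefore $(\tilde X,\xi)\ge c_0|p|-C$. Hence $(\nabla V,\tilde X)\le-1$ when $|p|\ge G_0$, for some $G_0\ge|\cI|$.

Consider the ball $\mathcal B=\{V\le1+\max_{|p|\le G_0}V\}$. On $\mathcal B$ we have $|\tilde X|\le C$ and
\[
V(p+\mu'\tilde X)=V(p)+\mu'(\nabla V,\tilde X)+\mu'^2|\tilde X|^2.
\]
For small $\lambda$, the step does not increase $V$ if $|p|\ge G_0$, and increases it by at most one otherwise. So $\mathcal B$ is preserved by Euler steps and by convex combinations. The initial polynomials satisfy $|p|\le|\cI|$. So does any polynomial changed by the limiter, because it is linear with traces in $\cI$. Thus all $p_j^{n,l}$ lie in $\mathcal B$.
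\end{proof}

Next we perturb $|p|^2$ by small cross terms, in the manner of hypocoercivity \cite{V09}. The perturbation has to be compatible with the limiter and with convex combinations, and it has to work at sonic points.

\begin{LEM}\label{lem-V}
There is a function $\cV(p,a)$ on $\cP\times\mathbb R$ with the following properties, where $g=|p|$, $e=e(p)$ and $\omega=|a|+g$.
\begin{enumerate}
\item $\hf g^2\le\cV\le2g^2$ and $|\nabla_p\cV|+|\partial_a\cV|\le Cg$. The function $\cV(\cdot,a)$ is convex, and its gradient is Lipschitz with constant $C$.
\item $\cV(\theta\Pi_1p,a)\le\cV(p,a)$ for $\theta\in[0,1]$.
\item If $\bar w\in\cI$, $a=f'(\bar w)$ and $g\le G$, then $(\nabla_p\cV,X(\bar w,p))\le-c_0\omega g^2+C\omega eg$.
\end{enumerate}
\end{LEM}
\begin{proof}
We first compute in the setting of item 3. We have $e\le Cg$, $|X|\le C\omega g$, and
\[
X=-2a\left(p'-\tfrac12\big(p(1)-p(-1)\big)\right)+O(g^2).
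\]
Since $(\xi p,p')=\frac14e^2-\hf g^2$, and $f''$ is bounded below on bounded sets,
\begin{align}
(p,X)&=-\int_{p(-1)}^{p(1)}yf'(\bar w+y)\,dy=O(\omega e^2),\label{eq-X1}\\
(\xi p,X)&=ag^2+O(|a|eg+g^3),\label{eq-X2}\\
(\xi,X)&=\int_{-1}^1f(\bar w+p)\,d\xi-f(\bar w+p(1))-f(\bar w+p(-1))\ge c_0g^2-C\omega e.\label{eq-X3}
\end{align}
Let $H=a(\xi p,p)+C_1g^2(\xi,p)$ and $\Gamma=H/\sqrt{a^2+g^2}$. The term $O(|a|g^3)$ coming from \eqref{eq-X2} is at most $a^2g^2+Cg^4$. So for a large constant $C_1$, \eqref{eq-X1}--\eqref{eq-X3} give
$(\nabla_pH,X)\ge(a^2+g^2)g^2-C\omega^2eg$.
Since $|H|\le C\omega g^2$, another use of \eqref{eq-X1} yields
\begin{equation}\label{eq-Gamma}
(\nabla_p\Gamma,X)\ge\tfrac12\omega g^2-C\omega eg .
\end{equation}
Let $\psi(p)=\varphi(e^2/g^2)$, where $\varphi$ is smooth, $\varphi(0)=1$ and $\varphi=0$ on $[1,\infty)$. Then $|1-\psi|\le Ce/g$ and $|\nabla\psi|\le Ce/g^2$. Also $|\Gamma|\le Cg^2$ and $|\nabla_p\Gamma|\le Cg$. Hence \eqref{eq-Gamma} holds for $\psi\Gamma$ as well. We define
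\[
\cV=g^2-\varepsilon\psi\Gamma,\qquad\cV(0,a)=0 .
\]
Item 3 follows from \eqref{eq-X1} and \eqref{eq-Gamma}.

For $p\ne0$ and all $a$, we have $|\nabla_p^m(\psi\Gamma)|\le Cg^{2-m}$ for $m=0,1,2$, and $|\partial_a(\psi\Gamma)|\le Cg$. This gives item 1 for small $\varepsilon$.

A linear $p$ has $e^2=6g^2$, so $\cV(\theta\Pi_1p,a)=\theta^2|\Pi_1p|^2$. If $e\ge g$, then $\cV(p,a)=g^2$ and item 2 is clear. The closed cone $\{e\le g\}$ contains no nonzero linear function. By compactness, $|\Pi_1p|^2\le(1-c_0)g^2$ on this cone, and item 2 follows for small $\varepsilon$.
\end{proof}

Fix a cell and a step. We drop the index $j$ and write
\begin{equation}\label{eq-cellnot}
\begin{gathered}
a=f'(\bar u^n),\qquad g=|p^n|,\qquad\omega=|a|+g,\qquad\cG^n=\cV(p^n,a)^{1/2},\\
e=\max_{l<s}e(p^{n,l}),\qquad K=\max_{l<s}K^{n,l},\qquad\sigma=\omega e+K.
\end{gathered}
\end{equation}

\begin{LEM}[Decay inside a cell]\label{lem-decay}
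Suppose that $\lambda$ is small, that the averages and traces of all stages lie in $\cI$, and that $|p^l|\le G$. Then for $0\le l\le s$,
\begin{equation}\label{eq-stage}
|p^l|\le C(g+\mu K),\qquad|\bar u^l-\bar u^0|\le C\mu\min(g+K,\sigma),
\end{equation}
and
\begin{equation}\label{eq-decay}
\cG^{n+1}\le(1-c_0\mu\omega)\cG^n+C\mu\sigma .
\end{equation}
\end{LEM}
\begin{proof}
In \eqref{eq-strong} we have $|X|\le C|p^l|$, $|r|\le CK$ and $|m|\le C(|f'(\bar u^l)|+|p^l|)e(p^l)+K$. The limiter does not increase $|p|$. Induction over the stages gives $|p^l|\le C(g+\mu K)$ and $|\bar u^l-\bar u^0|\le C\mu(g+K)$. Thus $|f'(\bar u^l)|+|p^l|\le C(\omega+K)$. Since $e\le C$, this implies $|m|\le C\sigma$, which completes \eqref{eq-stage}.

Consequently, an Euler step maps $p^l$ to $\tilde p=p^l+\mu'\big(X(\bar u^0,p^l)+O(\sigma)\big)$. We keep $a=f'(\bar u^0)$ fixed and use Taylor's formula with Lemma \ref{lem-V}. For small $\lambda$, the term $C\mu'^2|X|^2$ is absorbed by the negative term in item 3, and we obtain
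\[
\cV(\tilde p,a)\le\cV(p^l,a)-c_0\mu'(|a|+|p^l|)|p^l|^2+C(\mu\sigma g+\mu^2\sigma^2).
\]
By convexity, item 2 and \eqref{eq-sum}, keeping only the negative term with $l=0$,
\[
\cV(p^s,a)\le\cV(p^0,a)-c_0b_0\mu\omega g^2+C(\mu\sigma g+\mu^2\sigma^2).
\]
Replacing $a$ by $f'(\bar u^s)$ on the left costs at most $C|p^s|\mu\sigma$, which has the same form as the last term. Taking square roots gives \eqref{eq-decay}.
\end{proof}

\begin{COR}\label{cor-S}
Let $S^n=\sum_j|p_j^n|^2$. For small $\lambda$ and $h$,
\[
\tau\sum_{t^n\le T}S^n\le C_T,\qquad\max_{t^n\le T}\nm{u^n-\bar u^n}_{L^1(\Omega)}\le C_Th^{1/2}.
\]
\end{COR}
\begin{proof}
Let $y^n=\sum_jh_j\cG_j^n$, so that $y^0\le C_Th$. By \eqref{eq-decay} and Lemma \ref{lem-tv}, $y^{n+1}\le y^n-c_0\tau S^n+C_T\tau$. Summation gives the first bound. Since $(y^n)^2\le2|\Omega|hS^n$, the sequence $y^n$ decreases whenever it exceeds $C_Th^{1/2}$. This gives the second bound.
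\end{proof}

\begin{REM}\label{rem-P1}
For $k=1$ we have $|p|\le e(p)$. The conclusions of Lemma \ref{lem-linf} and Corollary \ref{cor-S} then follow directly from Lemma \ref{lem-tv}. They therefore also hold in the setting of Theorem \ref{thm-P1}.
\end{REM}

\subsection{Proof of Theorems \ref{thm-main} and \ref{thm-P1}}

\begin{DEF}\label{def-wave}
Let $\tau=1$, and consider a mesh of $\mathbb R$ that satisfies \eqref{eq-cfl}. An \emph{expansion wave} is a family $w^{n,i}$, $u^{n,i}$, $n\le-1$, with the following properties.
\begin{enumerate}
\item It satisfies \eqref{eq-rkdg}, where the relation $u^{n,i}=\Lambda w^{n,i}$ is replaced by (L1) and (L2) with $M=0$.
\item The averages $\bar u_j^{n,l}$ are nondecreasing in $j$. Their limits $u_L<u_R$ at $-\infty$ and $+\infty$ lie in $\cI$ and do not depend on $n$ and $l$.
\item $|p_j^{n,l}|\le G$, $\sum_j|p_j^{n,l}|^2<\infty$, and $\liminf_{N\to\infty}S^{-N}/N=0$.
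\end{enumerate}
\end{DEF}

\begin{PROP}\label{prop-liou}
There is no expansion wave in the setting of Theorem \ref{thm-main} with $\lambda$ small, nor in the setting of Theorem \ref{thm-P1}.
\end{PROP}

The two cases are proved in Sections \ref{sec-liou} and \ref{sec-P1}. Here we show that the proposition implies both theorems.

\begin{LEM}[Upward steps disappear]\label{lem-up}
As $h\to0$, we have $\tau\sum_{t^n\le T}\max_jz^n_{j+\hf}\to0$.
\end{LEM}
\begin{proof}
The maxima are nonnegative and bounded. Suppose that the claim fails. Then there is $\varepsilon>0$ such that, along a sequence of meshes, $\max_jz_{j+\hf}^n\ge\varepsilon$ for at least $\varepsilon/\tau$ values of $n$. We will construct an expansion wave.

\emph{Step 1: passing to the limit.} Set $\cC^n=S^n=0$ for $n<0$. By Lemma \ref{lem-tv}, Corollary \ref{cor-S} and Markov's inequality, one of these values, say $n_h$, satisfies
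\[
n_h\ge\tau^{-1/2},\qquad\sum_{m\ge1}2^{-m}\cC^{n_h-m}\le\tau^{1/2},\qquad\sum_{m\ge1}m^{-2}S^{n_h-2^m}\le C_T/\varepsilon .
\]
We rescale $x$ and $t$ by $\tau$, and shift the indices so that $n_h$ becomes $0$ and $z^0_{1/2}\ge\varepsilon$. Along a diagonal subsequence, all cell lengths, stage polynomials and coefficients $\chi_j^\pm$ converge. The limit satisfies item 1 of Definition \ref{def-wave}, and it satisfies \eqref{eq-harten}--\eqref{eq-P} with $M=0$. Each of its stages has $z\in\ell^1$. Moreover $S^{-2^m}\le C_Tm^2/\varepsilon$. By \eqref{eq-strong}, square summability of $|p_j|$ passes to all later stages, so item 3 holds.

\emph{Step 2: signs persist.} The limit has no cancellation. That is, all nonzero terms in the expression \eqref{eq-P} for $z^{n,i}_{j+\hf}$ have the same sign. The diagonals of the matrices $P$ are positive, and each stage enters a later one with positive weight. It follows that
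\begin{equation}\label{eq-sign}
z^{n,l}_{j+\hf}\ne0\quad\Longrightarrow\quad z^{n,l}_{j+\hf}\,z^0_{j+\hf}>0,
\end{equation}
where $z^0$ refers to the final time. For the same reason, if $\chi_j^-z_{j-\hf}\ne0$ in some Euler step, then $z^0_{j+\hf}$ has strictly the same sign as this term. If $\chi_j^+z_{j+\hf}\neq0$, then $z^0_{j-\hf}$ has strictly the same sign as that term.

\emph{Step 3: cutting out one wave.} Let $j_-\le0<j_+$, possibly infinite, delimit the maximal range of cells around $x_{1/2}$ on which $\bar u^0_j$ is strictly increasing. By \eqref{eq-sign}, the averages are nondecreasing on this range at all stages.

Suppose that $j=j_+$ is finite. Then $z^0_{j-\hf}>0\ge z^0_{j+\hf}$, and hence $z_{j-\hf}\ge0\ge z_{j+\hf}$ at all stages. By (L2), both traces in $I_j$ equal $\bar u_j$. By Step 2, $\chi_j^-z_{j-\hf}=\chi_j^+z_{j+\hf}=0$ in every Euler step. So \eqref{eq-mean} shows that $\bar u_j$ has the same value $u_R$ at all stages. Applying \eqref{eq-harten} to a step with $\beta_{il}>0$ shows that $\hat f_{j-\hf}=f(u_R)$ at all stages. We may therefore replace the solution by the constant $u_R$ on all cells $j\ge j_+$, and items 1 and 3 remain true.

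If $j_+=\infty$, the limit $u_R$ of the averages exists. It is the same at all stages, by \eqref{eq-mean} and $z\in\ell^1$. We treat $j_-$ in the same way. The result is an expansion wave, which contradicts Proposition \ref{prop-liou}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-P1}]
We use the preceding estimates up to time $T+1$. Let $\bar u_h$ be piecewise constant in $x$ and piecewise linear in $t$, with values $\bar u_j^n$. Let $\mathcal F$ be constant in $t$ on $(t^n,t^{n+1})$ and piecewise linear in $x$, with value $\sum_lb_l\hat f^{n,l}_{j+\hf}$ at $x_{j+\hf}$. By \eqref{eq-rkdg} and Lemma \ref{lem-tv},
\[
\partial_t\bar u_h+\partial_x\mathcal F=0,\qquad\nm{\mathcal F-f(\bar u_h)}_{L^1(\Omega)}\le C_Th,\qquad|\bar u_h|_{BV(\Omega)}+\nm{\partial_t\bar u_h}_{L^1(\Omega)}\le C_T .
\]
Thus every sequence $h\to0$ has a subsequence along which $\bar u_h$ converges in $C([0,T];L^1(\Omega))$ to a bounded function $u$ with $u(\cdot,0)=u_0$.

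To verify the entropy inequalities, we use a mollification argument of the type in \cite{CET94}. Fix $\ell\ge1$, and let $\varrho$ be a standard nonnegative mollifier in $x$ of width $\ell h$. Set
\[
U=\varrho*\bar u_h,\qquad\Theta=\varrho*f(\bar u_h)-f(U),\qquad r=\varrho*(\mathcal F-f(\bar u_h)).
\]
By Jensen's inequality, $\Theta\ge0$. At each time we also have
\[
\nm{\Theta}_{L^1}+\nm{r}_{L^1}+\nm{U-\bar u_h}_{L^1}\le C_T\ell h,\qquad\nm{r}_{L^\infty}\le\frac{C_T}\ell,\qquad\nm{\partial_xU}_{L^1}\le C_T,
\]
and $\partial_xU\le C_Th^{-1}z^*(t)$, where $z^*(t)$ is the largest upward jump of $\bar u_h(\cdot,t)$. For a convex entropy $\eta\in C^2$ with entropy flux $q$,
\[
\partial_t\eta(U)+\partial_xq(U)=-\partial_x\big(\eta'(U)(\Theta+r)\big)+\eta''(U)\,\partial_xU\,(\Theta+r).
\]
Testing with $0\le\phi\in C_c^\infty(\Omega\times(0,T))$ gives
\[
-\iint\big(\eta(U)\partial_t\phi+q(U)\partial_x\phi\big)\,dx\,dt\le C_{T,\eta,\phi}\Big(\ell h+\frac1\ell+\ell\int_0^Tz^*(t)\,dt\Big).
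\]
We let $h\to0$, using Lemma \ref{lem-up}, and then let $\ell\to\infty$. It follows that $u$ satisfies all entropy inequalities. By Kru\v zkov's uniqueness theorem \cite{K70}, $u$ is the entropy solution and the whole family $\bar u_h$ converges. Corollary \ref{cor-S} now gives \eqref{eq-conv}.
\end{proof}

\section{Nonexistence of expansion waves}\label{sec-liou}

Suppose that an expansion wave is given. Recall that now $\tau=1$ and $\mu_j=1/h_j$. We set
\[
\delta=u_R-u_L,\qquad u_*=\frac{u_L+u_R}2,\qquad\cA=\frac\delta2\big(f(u_L)+f(u_R)\big)-\int_{u_L}^{u_R}f(v)\,dv>0 .
\]
By (L2), all traces lie in $[u_L,u_R]$, $|[u]_{j+\hf}|\le z_{j+\hf}$ and $e(p_j)\le\sqrt2\,z_{j+\hf}$. Hence, at every stage,
\begin{equation}\label{eq-l2}
\sum_j[u]_{j+\hf}^2\le\delta^2,\qquad\sum_je(p_j)^2\le2\delta^2.
\end{equation}
We will derive contradictory bounds for the energy increments
\[
\Delta^n=\sum_j\Big(\nm{u^{n+1}-u_*}_j^2-\nm{u^n-u_*}_j^2\Big).
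\]
This series converges absolutely, because $\nm{u-u_*}_j^2=h_j\big((\bar u_j-u_*)^2+|p_j|^2\big)$ and $\bar u^{n+1}-\bar u^n\in\ell^1$.

\subsection{The energy balance}\label{sec-bal}

The two lemmas in this subsection hold in the settings of both theorems.

\begin{LEM}\label{lem-lower}
As $N\to\infty$, we have $\sum_{n=-N}^{-1}\Delta^n\ge-S^{-N}/\lambda_0-o(N)$.
\end{LEM}
\begin{proof}
The polynomials $p_j$ contribute at least $-S^{-N}/\lambda_0$. Since $(\bar u_j^{-N}-u_*)^2\le\delta^2/4$, the averages with $|j|\le3sN$ contribute at least
\[
-\sum_{|j|\le3sN}h_j(\bar u_j^0-u_L)(u_R-\bar u_j^0).
\]
This is $o(N)$, because the summand tends to zero as $|j|\to\infty$. By \eqref{eq-mean}, $\bar u^n_{j-s}\le\bar u_j^{n+1}\le\bar u^n_{j+s}$. For $-N\le n\le-1$, it follows that
\[
\sum_{j>3sN}|\bar u_j^{n+1}-\bar u_j^n|\le2s\big(u_R-\bar u^n_{3sN-s}\big)\le2s\big(u_R-\bar u^0_{sN}\big)=o(1).
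\]
So the averages with $j>3sN$ contribute $o(N)$. The same holds for $j<-3sN$.
\end{proof}

For a fixed step, let $F_l=L_hu^{n,l}$, and let $d_i=w^{n,i}-u^{n,i}$ be the part removed by the limiter. These functions lie in $L^2(\mathbb R)$.

\begin{LEM}\label{lem-energy}
There are real constants $q_{lm}=q_{ml}$ and $\tilde q_{il}$, depending only on the RK method, such that
\begin{equation}\label{eq-energy}
\Delta^n\le-2\cA-2\sum_lb_lD^{n,l}+\mathcal Q^n,
\end{equation}
where
\[
\mathcal Q^n=\sum_{l,m}q_{lm}\ip{F_l,F_m}+\sum_{i,l}\tilde q_{il}\ip{d_i,F_l}-\sum_i\gamma_i\nm{d_i}^2 .
\]
Moreover, for real $y$,
\begin{equation}\label{eq-q}
y^2\sum_{l,m}q_{lm}R_l(\ii y)\overline{R_m(\ii y)}=|R(\ii y)|^2-1.
\end{equation}
\end{LEM}
\begin{proof}
By (L1), $\ip{u^{n,i}-u_*,d_i}_j\ge0$. For $\alpha_{il}>0$, put $v_{il}=u^{n,l}-u_*+(\beta_{il}/\alpha_{il})F_l$. Then
\[
\nm{u^{n,i}-u_*}_j^2+\nm{d_i}_j^2\le\nm{w^{n,i}-u_*}_j^2=\sum_l\alpha_{il}\nm{v_{il}}_j^2-\hf\sum_{l,m}\alpha_{il}\alpha_{im}\nm{v_{il}-v_{im}}_j^2 .
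\]
Each difference $v_{il}-v_{im}$ is a fixed linear combination of the $F$'s and the $d$'s. We expand the squares, discard the nonpositive part of the last sum that is quadratic in the $d$'s, and apply \eqref{eq-sum}. The energy increment on $I_j$ is then at most $2\sum_lb_l\ip{u^{n,l}-u_*,F_l}_j$ plus the contribution of $I_j$ to a form $\mathcal Q^n$ as stated.

As in \cite{JS94}, the volume integral in \eqref{eq-Lh} with $v=w-u_*$ is that of an exact derivative. Summing over the cells, and including the terms at $\pm\infty$, gives
\[
\sum_j\ip{u^{n,l}-u_*,F_l}_j=-D^{n,l}-\cA .
\]
This proves \eqref{eq-energy}. When all $d_i$ vanish, the above algebra is an identity in any real inner product space. Applying it in $\mathbb C$, with $u_*=0$, $u^n=1$ and $F_l=\ii yu^{n,l}$, gives \eqref{eq-q}.
\end{proof}

\subsection{The RK method and the limiter}

For the rest of this section, we use the assumptions of Theorem \ref{thm-main}. Let $v_0$ minimize $|f'|$ on $[u_L,u_R]$, and set $c=f'(v_0)$ and $\nu=\nu(v_0)\ge|c|$. Let $Z$ be the DG operator \eqref{eq-Lh} for the linear flux $cw$, with the numerical flux $\frac c2(w^-+w^+)-\frac\nu2[w]$. We write
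\[
\jn{v,w}=\nu\sum_j[v]_{j+\hf}[w]_{j+\hf},\qquad\jn{w}^2=\jn{w,w}.
\]
For $v,w\in V_h\cap L^2(\mathbb R)$, integration by parts and inverse estimates give
\begin{equation}\label{eq-Z}
\ip{Zv,w}+\ip{v,Zw}=-\jn{v,w},\qquad\nm{Zw}\le C\lambda\nm{w},\qquad\jn{w}^2\le C\lambda\nm{w}^2 .
\end{equation}
Let $Z_0=-c\,\partial_x$, taken cell by cell. Then $\nm{Z_0w}_j\le C\lambda\nm{w}_j$. Also $\nm{(Z-Z_0)w}\le C\sqrt\lambda\,\jn{w}$, and this bound does not require $w\in L^2$.

In this subsection we write $u=u^n$. Then $Zu\in L^2$, although $u$ is not in $L^2$. For small $\lambda$, the quantity $\cJ^2=\sum_{a\ge0}\jn{Z^au}^2$ is finite. From $Z^a-Z_0^a=\sum_{b<a}Z_0^{a-1-b}(Z-Z_0)Z^b$, we obtain for any fixed polynomial $P$ that
\begin{equation}\label{eq-ZZ0}
\nm{P(Z)u-P(Z_0)u}\le C\sqrt\lambda\,\cJ .
\end{equation}

Write $|R(\ii y)|^2-1=\beta y^{2\rho}+O(y^{2\rho+2})$, with $\beta\ne0$ and $\rho\ge1$. Assumption \ref{as-lin} says that $\beta<0$ or $\rho\ge k+1$.

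\begin{LEM}[Modified energy]\label{lem-mod}
There are positive constants $\kappa_a$, depending only on the RK method, such that for small $\lambda$ the functional $\cE(u)=\sum_{a=1}^{\rho-1}\kappa_a\nm{Z^au}^2$ satisfies
\[
\sum_{l,m}q_{lm}\ip{R_l(Z)Zu,R_m(Z)Zu}+\cE(R(Z)u)-\cE(u)\le-c_0\sum_{a\ge1}\jn{Z^au}^2+C\lambda\jn{u}^2 .
\]
\end{LEM}
\begin{proof}
We use the reduction of \cite{SS19,XZSW19}. By repeated use of the first identity in \eqref{eq-Z}, any real symmetric form $\sum c_{ab}\ip{Z^av,Z^bv}$ with $v\in L^2$ can be written as
\[
\sum_a\beta_a\nm{Z^av}^2+\sum_{a,b}\gamma_{ab}\jn{Z^av,Z^bv},
\]
with coefficients independent of $Z$. The choice $Z=\ii y$, for which the second sum is absent, shows that $\sum\beta_ay^{2a}=\sum c_{ab}(\ii y)^a(-\ii y)^b$. Also, by \eqref{eq-Z},
\begin{equation}\label{eq-high}
\sum_{a>\rho}\nm{Z^au}^2+\sum_{a\ge\rho}\jn{Z^au}^2\le C\lambda\nm{Z^\rho u}^2 .
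\end{equation}
We apply the reduction with $v=Zu$ and use \eqref{eq-q}. The first sum in the lemma is then at most
\[
(\beta+C\lambda)\nm{Z^\rho u}^2+C\sum_{1\le a<\rho}\jn{Z^au}^2 .
\]
For the form $\nm{R(Z)v}^2-\nm{v}^2$, the coefficient of $\jn{v}^2$ is $-R'(0)=-1$, and $\beta_a=0$ for $a<\rho$. With $v=Z^au$ and $1\le a<\rho$, Young's inequality gives
\[
\nm{R(Z)Z^au}^2-\nm{Z^au}^2\le-\hf\jn{Z^au}^2+C\sum_{a<b<\rho}\jn{Z^bu}^2+C\lambda\nm{Z^\rho u}^2 .
\]
We choose $\kappa_1,\kappa_2,\dots,\kappa_{\rho-1}$ large, in this order. The left side in the lemma is then at most
\[
(\beta+C\lambda)\nm{Z^\rho u}^2-\sum_{1\le a<\rho}\jn{Z^au}^2 .
\]
If $\beta<0$, the claim follows from \eqref{eq-high}. If $\rho\ge k+1$, then $Z_0^\rho u=0$, and \eqref{eq-ZZ0} gives $\nm{Z^\rho u}^2\le C\lambda\cJ^2$. The claim again follows from \eqref{eq-high}.
\end{proof}

We now include the limiter and the nonlinear remainders $N_l=F_l-Zu^{n,l}$. Let
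\[
\mathsf x_j=\nm{Zu^n}_{L^1(I_j)},\qquad\mathsf y_j^l=\nm{N_l}_{L^1(I_j)}.
\]

\begin{LEM}[Effect of the limiter]\label{lem-limiter}
There is an integer $m_0$, depending only on the RK method, such that for small $\lambda$,
\[
\mathcal Q^n+\cE(u^{n+1})-\cE(u^n)\le C\sqrt\lambda\,\jn{u^n}^2+C\lambda\sum_l\Big(\sum_j(\mathsf y_j^l)^2+\sum_{|i-j|\le m_0}\mathsf x_i\,\mathsf y_j^l\Big).
\]
\end{LEM}
\begin{proof}
Write $\nm{N}=\sum_l\nm{N_l}$ and $\nm{d}=\sum_i\nm{d_i}$. In this proof, $P$ and $\tilde P$, with or without indices, are polynomials determined by the RK method. Solving the recursion \eqref{eq-rkdg} gives
\begin{equation}\label{eq-duh}
u^{n,i}=R_i(Z)u+\sum_lP_{il}(Z)N_l+\sum_m\tilde P_{im}(Z)d_m .
\end{equation}
We insert this into $F_l=Zu^{n,l}+N_l$ and into $\cE(u^{n+1})$. In both places, the $d_m$ acquire at least one factor $Z$. The left side in the lemma thus equals the left side in Lemma \ref{lem-mod}, minus $\sum\gamma_i\nm{d_i}^2$, plus terms of three kinds.

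\emph{Terms without $u$.} These are bounded by $C(\nm{N}^2+\nm{N}\nm{d}+\lambda\nm{d}^2)$.

\emph{Terms $\ip{P(Z)Zu,\tilde P(Z)N_l}$.} The operator $Z$ couples only neighboring cells, and
\[
\nm{Zw}_{L^1(I_j)}\le C\lambda\sum_{|i-j|\le1}\nm{w}_{L^1(I_i)},\qquad|\ip{v,w}_j|\le C\lambda\nm{v}_{L^1(I_j)}\nm{w}_{L^1(I_j)} .
\]
So these terms are bounded by $C\lambda\sum_{|i-j|\le m_0}\mathsf x_i\mathsf y_j^l$. In the same way, $\nm{N}^2\le C\lambda\sum_{l,j}(\mathsf y_j^l)^2$.

\emph{Terms $\ip{P(Z)Zu,\tilde P(Z)d_i}$.} We move $\tilde P(Z)$ to the first argument by \eqref{eq-Z} and then use \eqref{eq-ZZ0}. Up to an error $C\sqrt\lambda\,\cJ\nm{d_i}$, the term equals $\ip{\tilde P(-Z_0)P(Z_0)Z_0u,d_i}$. Let $\Omega_i$ be the union of the cells on which $d_i\ne0$. The function $d_i$ has zero cell averages, while $Z_0\Pi_1u$ is piecewise constant. Hence
\begin{equation}\label{eq-key}
|\ip{\tilde P(-Z_0)P(Z_0)Z_0u,d_i}|\le C\lambda\nm{(I-\Pi_1)u}_{L^2(\Omega_i)}\nm{d_i}.
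\end{equation}
By (L1), $u^{n,i}$ is linear on each cell of $\Omega_i$. So \eqref{eq-duh} and \eqref{eq-ZZ0} give
\[
\nm{(I-\Pi_1)R_i(Z_0)u}_{L^2(\Omega_i)}\le C\big(\sqrt\lambda\,\cJ+\nm{N}+\nm{d}\big).
\]
The operator $R_i(Z_0)=I+O(\lambda)$ acts cell by cell and preserves linear functions. The left side is therefore at least $\hf\nm{(I-\Pi_1)u}_{L^2(\Omega_i)}$. With \eqref{eq-key}, all terms of the third kind are bounded by $C\sqrt\lambda\,(\cJ^2+\nm{N}^2+\nm{d}^2)$.

For small $\lambda$, the terms containing $d$ are absorbed by $-\sum\gamma_i\nm{d_i}^2$, at the cost of $C\nm{N}^2$. The term $C\sqrt\lambda\,\cJ^2$ is absorbed by Lemma \ref{lem-mod}, except for $C\sqrt\lambda\,\jn{u}^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-liou} for general $k$}

It remains to bound the right side in Lemma \ref{lem-limiter} by the dissipation and $\delta^3$, uniformly as $\delta$ or $c$ tends to zero. For each cell and stage, define
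\[
g=|p|,\qquad\omega=|f'(\bar u)|+g,\qquad\varpi=\min(|f'(\bar u)|,\delta)+g\le\omega,\qquad Y=\varpi\omega g^2 .
\]

\begin{LEM}\label{lem-Y}
For small $\lambda$,
\[
\sum_{n=-N}^{-1}\sum_{l<s}\sum_jY_j^{n,l}\le\frac C{\lambda_0}S^{-N}+C\sum_{n=-N}^{-1}\Big(\delta^3+\sum_{l<s}D^{n,l}\Big).
\]
\end{LEM}
\begin{proof}
Fix a cell. We use the notation \eqref{eq-cellnot}, and $\varpi$ and $Y$ refer to the stage $l=0$. Let $\zeta^n=\min(|f'(\bar u^n)|,\delta)$ and $W^n=\zeta^n(\cG^n)^2+(\cG^n)^3$. Then $W^n$ is comparable to $\varpi g^2$. By \eqref{eq-stage}, $|\zeta^{n+1}-\zeta^n|\le C\mu\sigma$. Squaring and cubing \eqref{eq-decay}, we obtain
\[
W^{n+1}\le W^n-c_0\mu Y+C\mu\big(\omega\varpi eg+K\varpi g+\zeta^n\sigma^2+\sigma^3\big).
\]
Since $e\le\sqrt2\,\delta$, the last two terms are at most $C(\delta e^2+K^2)$. For $\varepsilon>0$, we have $K\varpi g\le\varepsilon Y+K^2/\varepsilon$. If $e\le\varepsilon g$, then $\omega\varpi eg\le\varepsilon Y$. Otherwise $g<e/\varepsilon$, and $\omega\varpi eg\le C_\varepsilon\delta e^2$. With a small fixed $\varepsilon$, it follows that
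\[
W^{n+1}\le W^n-c_0\mu Y+C\mu(\delta e^2+K^2).
\]
For the other stages, \eqref{eq-stage} gives $Y^l\le CY$ if $K\le g$, and $Y^l\le C|p^l|^2\le CK^2$ if $K>g$. We now divide by $\mu\ge\lambda_0$, sum over $n$ and $j$, and use \eqref{eq-l2} and Proposition \ref{prop-D}.
\end{proof}

Let $J_j=|[u]_{j-\hf}|+|[u]_{j+\hf}|$. The error formula for the trapezoidal rule gives $D_{j+\hf}=\hf Q[u]^2+O(|[u]|^3)$, and Assumption \ref{as-reg} gives $Q=\nu+O(\delta)$. Hence, by \eqref{eq-l2}, at every stage
\begin{equation}\label{eq-J}
(\nu+\delta)\sum_jJ_j^2\le C(D+\delta^3).
\end{equation}
By the choice of $v_0$, we have $|c|\le|f'(\bar u_j)|$ and $|f'(\bar u_j)-c|\le C\min(|f'(\bar u_j)|,\delta)$. The quantities $A_j$ and $B_j$ for $L_h$ and for $Z$ differ by $O(\delta J_j)$. Comparing the forms \eqref{eq-strong} of the two operators, we find
\[
\mathsf x_i\le C\big(|c|g_i^0+\nu J_i^0\big),\qquad\mathsf y_j^l\le C\big(\varpi_j^lg_j^l+\delta J_j^l\big).
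\]
In particular, $(\mathsf y_j^l)^2\le C\big(Y_j^l+\delta(J_j^l)^2\big)$ and $\nu J_i^0\mathsf y_j^l\le C\nu(J_i^0)^2+(\mathsf y_j^l)^2$. We claim that also
\[
|c|g_i^0\,\mathsf y_j^l\le C\big(Y_i^0+Y_j^l+\delta(J_j^l)^2\big).
\]
If $|c|\le\delta$, then $|f'(\bar u)|\le C\delta$ and $\omega\le C\varpi$ everywhere. So $(cg_i^0)^2\le CY_i^0$, and the claim follows. If $|c|>\delta$, then $\varpi=\delta+g$ everywhere. By considering the larger of $g_i^0$ and $g_j^l$, we get $|c|g_i^0(\delta+g_j^l)g_j^l\le Y_i^0+Y_j^l$. In addition, $|c|\delta g_i^0J_j^l\le Y_i^0+C\delta(J_j^l)^2$. This proves the claim.

These bounds, together with \eqref{eq-J}, Lemma \ref{lem-energy} and Lemma \ref{lem-limiter}, yield
\[
\Delta^n+\cE(u^{n+1})-\cE(u^n)\le-2\cA-2\sum_lb_lD^{n,l}+C\sqrt\lambda\Big(\delta^3+\sum_lD^{n,l}+\sum_{l,j}Y_j^{n,l}\Big).
\]
We sum over $n$ and apply Lemma \ref{lem-Y}. Note that $b_l>0$, $\cA\ge c_0\delta^3$ and $0\le\cE(u^n)\le C(S^n+\delta^2)$. For small $\lambda$, we conclude that
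\[
\sum_{n=-N}^{-1}\Delta^n\le-\cA N+\frac C{\lambda_0}\big(S^{-N}+\delta^2\big).
\]
Along a sequence with $S^{-N}=o(N)$, this contradicts Lemma \ref{lem-lower}. The proof of Theorem \ref{thm-main} is complete. \qed

\section{Applications}\label{sec-app}

\subsection{The usual RKDG schemes}

\begin{EX}[TVB limiter]
Let $\bar m(a,b,b')=a$ if $|a|\le Mh_j^2$, and $\bar m(a,b,b')=\operatorname{minmod}(a,b,b')$ otherwise. The limiter of \cite{C98,CS01} applies $\bar m(\cdot,z_{j-\hf},z_{j+\hf})$ to $p_j(1)$ and to $-p_j(-1)$. If neither value changes, $w$ is kept on $I_j$. Otherwise, with $\Pi_1p_j=\varsigma_j\xi$, it is replaced by $\bar w_j+\bar m(\varsigma_j,z_{j-\hf},z_{j+\hf})\xi$. Both (L1) and (L2) hold for every $M\ge0$. They also hold if the slope in a troubled cell is reduced further, as in the MUSCL limiter.
\end{EX}

\begin{EX}[Numerical fluxes]
Let $f\in C^2$ with $f''>0$. For the Godunov and Engquist--Osher fluxes, $Q=|f(b)-f(a)|/|b-a|$ if $f'$ has no zero between $a$ and $b$, and $Q=O(|b-a|)$ otherwise. For the local Lax--Friedrichs flux, $Q=\max(|f'(a)|,|f'(b)|)$. In these three cases, Assumption \ref{as-reg} holds with $\nu=|f'|$. For the global Lax--Friedrichs flux, it holds with a constant $Q=\nu\ge\max_\cI|f'|$.
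\end{EX}

\begin{EX}[Time discretizations]
Every method of order at least $2k$ satisfies Assumption \ref{as-lin}. The third order method of Shu and Osher \cite{SO88} has $|R(\ii y)|^2=1-\frac{y^4}{12}+\frac{y^6}{36}$, so it is admissible for every $k$. For a fourth order method with $R(y)=\sum a_my^m$, the coefficient of $y^6$ in $|R(\ii y)|^2$ is $2(a_5-a_6)-\frac1{72}$. It is negative for the five-stage method of \cite{SR02} and the ten-stage method of \cite{Ke08}. These methods are therefore also admissible for every $k$.
\end{EX}

\subsection{The piecewise linear scheme}\label{sec-P1}

We prove Proposition \ref{prop-liou} in the setting of Theorem \ref{thm-P1}. By Lemma \ref{lem-lower}, it suffices to show that an expansion wave would satisfy $\Delta^n\le-\cA/10$ for every $n$.

For the two-stage method, we repeat the proof of Lemma \ref{lem-energy}, now keeping all terms in $d_1$. This gives
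\begin{equation}\label{eq-heun}
\Delta^n\le-2\cA-D^0-D^1+\tfrac14\nm{F_1-F_0}^2+\tfrac12\ip{F_0+F_1,d_1}-\tfrac34\nm{d_1}^2 .
\end{equation}
In this subsection, let $c$ be the slope of the chord of $f$ over $[u_L,u_R]$, and let $r$ be $f$ minus this chord. All slopes of $f$ on $\cI$ lie in $[-L_2,L_1]$, so $|c|\le L$. At each stage, write $u|_{I_j}=\bar u_j+\varsigma_j\xi$ and define
\[
E_j=r(\bar u_j+\varsigma_j)-r(\bar u_j-\varsigma_j),\qquad\Phi_j=f(\bar u_j+\varsigma_j)+f(\bar u_j-\varsigma_j)-\int_{-1}^1f(\bar u_j+\varsigma_j\xi)\,d\xi .
\]

\begin{LEM}\label{lem-area}
At each stage, $\sum_jE_j^2\le2L\cA$ and $\sum_j\Phi_j^2\le L\cA$.
\end{LEM}
\begin{proof}
By (L2), $\varsigma_j\ge0$ and $[\bar u_j-\varsigma_j,\bar u_j+\varsigma_j]\subset[\bar u_{j-1},\bar u_{j+1}]$. So the intervals with even $j$ have disjoint interiors, and so do those with odd $j$. Let $r_*=\max_{[u_L,u_R]}|r|$. By convexity, $r_*\le L\delta/4$ and $\cA\ge\delta r_*/2$, and $r$ has total variation $2r_*$. Thus $|E_j|\le r_*$ and $\sum|E_j|\le4r_*$, which gives $\sum E_j^2\le4r_*^2\le2L\cA$.

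Let $\cA_j$ be the area between $f$ and its chord over $[\bar u_j-\varsigma_j,\bar u_j+\varsigma_j]$. Then $\varsigma_j\Phi_j=\cA_j\le L\varsigma_j^2/2$, and so $\Phi_j^2\le L\cA_j/2$. Finally, $\sum\cA_j\le2\cA$ by the same disjointness.
\end{proof}

We fix a cell and drop $j$. By \eqref{eq-Lh}, $F_l=\mu(m^l+3T^l\xi)$, where
\[
T=A+B-\Phi,\qquad m=-(2c\varsigma+E+V),\qquad V=A-B .
\]
Write $d_1=\mu d\,\xi$, so that $\varsigma^1-\varsigma^0=\mu(3T^0-d)$. The contribution of the cell to the last three terms of \eqref{eq-heun} is $\mu\Psi$, with
\[
\Psi=\tfrac14(m^1-m^0)^2+\tfrac34(T^1-T^0)^2+\tfrac12(T^0+T^1)d-\tfrac14d^2 .
\]
Since $\mu|c|\le\frac1{10}$, we have $|m^1-m^0|\le\frac35|T^0|+\frac15|d|+|V^0|+|V^1|+|E^1-E^0|$. The weighted Cauchy--Schwarz inequality, with $\frac{24}{25}+\frac6{25}+\frac25+\frac25+2=4$, gives
\[
\tfrac14(m^1-m^0)^2\le\tfrac38(T^0)^2+\tfrac16d^2+\tfrac52(V^0)^2+\tfrac52(V^1)^2+\tfrac12(E^1-E^0)^2 .
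\]
We also have $\hf(T^0+T^1)d\le\frac34(T^0+T^1)^2+\frac1{12}d^2$ and $T^2\le\frac43(A+B)^2+4\Phi^2$. The terms in $d^2$ cancel, and we obtain
\[
\Psi\le\sum_{l=0}^1\Big(\tfrac{15}8(T^l)^2+\tfrac52(V^l)^2+(E^l)^2\Big)\le\sum_{l=0}^1\Big(5(A^l)^2+5(B^l)^2+\tfrac{15}2(\Phi^l)^2+(E^l)^2\Big).
\]
By Proposition \ref{prop-D} and Lemma \ref{lem-area}, the sum of the right side over all cells is at most $10L(D^0+D^1)+19L\cA$. Since $\mu_jL\le\frac1{10}$, \eqref{eq-heun} yields $\Delta^n\le-\cA/10$. The proof of Theorem \ref{thm-P1} is complete. \qed

\section{Conclusions}\label{sec-con}

We have shown that the explicit RKDG method with the TVB limiter converges to the entropy solution of a one-dimensional conservation law with $f''>0$, at a fixed and sufficiently small CFL number. The result covers all polynomial degrees, quasi-uniform meshes, sonic points and the usual numerical fluxes. Concave fluxes are covered by the substitution $u\mapsto-u$. The scheme needs no additional entropy mechanism: the limiter confines any violation of the entropy condition to a single monotone wave, and a linearly stable RK method cannot sustain such a wave.

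The analysis has several limitations. For $k\ge2$ we have not computed $\lambda_\star$, and the value given by the proof may be far below the CFL number $1/(2k+1)$ used in practice. For $k=1$, our constant $1/10$ should be compared with the linear stability limit $1/3$. The compactness argument gives no rate of convergence, and quadrature errors in \eqref{eq-Lh} are not treated. Finally, for $k\ge2$ there is another common form of the limiter, going back to \cite{CS89}, which rebuilds a quadratic polynomial from the two limited traces in a troubled cell. It can increase the $L^2$ norm and violates (L1), so it is not covered. For $k=1$ the two forms coincide.

\begin{thebibliography}{99}\small

\bibitem{A04} M. Ainsworth, Dispersive and dissipative behaviour of high order discontinuous Galerkin finite element methods, \emph{J. Comput. Phys.} 198 (2004), 106--130.

\bibitem{C98} B. Cockburn, An introduction to the discontinuous Galerkin method for convection-dominated problems, in \emph{Advanced Numerical Approximation of Nonlinear Hyperbolic Equations}, Lecture Notes in Math. 1697, Springer, 1998.

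\bibitem{CG96} B. Cockburn and P.-A. Gremaud, Error estimates for finite element methods for scalar conservation laws, \emph{SIAM J. Numer. Anal.} 33 (1996), 522--554.

\bibitem{CS89} B. Cockburn and C.-W. Shu, TVB Runge--Kutta local projection discontinuous Galerkin finite element method for conservation laws II: General framework, \emph{Math. Comp.} 52 (1989), 411--435.

\bibitem{CS01} B. Cockburn and C.-W. Shu, Runge--Kutta discontinuous Galerkin methods for convection-dominated problems, \emph{J. Sci. Comput.} 16 (2001), 173--261.

\bibitem{CET94} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem{H83} A. Harten, High resolution schemes for hyperbolic conservation laws, \emph{J. Comput. Phys.} 49 (1983), 357--393.

\bibitem{JJS95} J. Jaffr\'e, C. Johnson and A. Szepessy, Convergence of the discontinuous Galerkin finite element method for hyperbolic conservation laws, \emph{Math. Models Methods Appl. Sci.} 5 (1995), 367--386.

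\bibitem{JS94} G.-S. Jiang and C.-W. Shu, On a cell entropy inequality for discontinuous Galerkin methods, \emph{Math. Comp.} 62 (1994), 531--538.

\bibitem{J09} N. Jiang, On the convergence of fully-discrete high-resolution schemes with van Leer's flux limiter for conservation laws, \emph{Methods Appl. Anal.} 16 (2009), 403--422.

\bibitem{Ke08} D. I. Ketcheson, Highly efficient strong stability-preserving Runge--Kutta methods with low-storage implementations, \emph{SIAM J. Sci. Comput.} 30 (2008), 2113--2136.

\bibitem{K70} S. N. Kru\v zkov, First order quasilinear equations in several independent variables, \emph{Math. USSR-Sb.} 10 (1970), 217--243.

\bibitem{LL99} P. G. LeFloch and J.-G. Liu, Generalized monotone schemes, discrete paths of extrema, and discrete entropy conditions, \emph{Math. Comp.} 68 (1999), 1025--1055.

\bibitem{LS95} P.-L. Lions and P. E. Souganidis, Convergence of MUSCL and filtered schemes for scalar conservation laws and Hamilton--Jacobi equations, \emph{Numer. Math.} 69 (1995), 441--470.

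\bibitem{LGJS26} Y. Liu, W. Guo, Y. Jiang and Z. Sun, A limiter-based approach to construct high-order fully-discrete entropy stable explicit DG schemes for hyperbolic conservation laws, arXiv:2603.27478, 2026.

\bibitem{OT88} S. Osher and E. Tadmor, On the convergence of difference approximations to scalar conservation laws, \emph{Math. Comp.} 50 (1988), 19--51.

\bibitem{SO88} C.-W. Shu and S. Osher, Efficient implementation of essentially non-oscillatory shock-capturing schemes, \emph{J. Comput. Phys.} 77 (1988), 439--471.

\bibitem{SR02} R. J. Spiteri and S. J. Ruuth, A new class of optimal high-order strong-stability-preserving time discretization methods, \emph{SIAM J. Numer. Anal.} 40 (2002), 469--491.

\bibitem{Sun26} Z. Sun, Fully discrete multi-entropy-stable compact Runge--Kutta discontinuous Galerkin methods for hyperbolic conservation laws, arXiv:2610.18837, 2026.

\bibitem{SS19} Z. Sun and C.-W. Shu, Strong stability of explicit Runge--Kutta time discretizations, \emph{SIAM J. Numer. Anal.} 57 (2019), 1158--1182.

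\bibitem{SS20} Z. Sun and C.-W. Shu, Error analysis of Runge--Kutta discontinuous Galerkin methods for linear time-dependent partial differential equations, arXiv preprint, 2020.

\bibitem{V09} C. Villani, Hypocoercivity, \emph{Mem. Amer. Math. Soc.} 202 (2009), no. 950.

\bibitem{WS26} Y. Wei and C.-W. Shu, A class of high-order discontinuous-Galerkin methods satisfying infinitely many entropy conditions with provable error estimates and strong convergence for general nonlinear conservation laws, arXiv:2609.04687, 2026.

\bibitem{XZSW19} Y. Xu, Q. Zhang, C.-W. Shu and H. Wang, The $L^2$-norm stability analysis of Runge--Kutta discontinuous Galerkin methods for linear hyperbolic equations, \emph{SIAM J. Numer. Anal.} 57 (2019), 1574--1601.

\bibitem{Y96} H. Yang, On wavewise entropy inequalities for high-resolution schemes I: The semidiscrete case, \emph{Math. Comp.} 65 (1996), 45--67.

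\bibitem{Y98} H. Yang, On wavewise entropy inequalities for high-resolution schemes II: Fully discrete MUSCL schemes with exact evolution in small time, \emph{SIAM J. Numer. Anal.} 36 (1998), 1--31.

\bibitem{ZS04} Q. Zhang and C.-W. Shu, Error estimates to smooth solutions of Runge--Kutta discontinuous Galerkin methods for scalar conservation laws, \emph{SIAM J. Numer. Anal.} 42 (2004), 641--666.

\bibitem{ZS10} Q. Zhang and C.-W. Shu, Stability analysis and a priori error estimates of the third order explicit Runge--Kutta discontinuous Galerkin method for scalar conservation laws, \emph{SIAM J. Numer. Anal.} 48 (2010), 1038--1063.

\end{thebibliography}

\end{document}
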